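\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bx}{\mathbf x}
\newcommand{\ti}{\widetilde}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\hgt}{ht}
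\DeclareMathOperator{\diag}{diag}

\title[Equidistribution of Gritsenko lifts]{The mass and the zeros of Gritsenko lifts equidistribute in every dimension $n\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove holomorphic quantum unique ergodicity, unconditionally and with a power saving, for Gritsenko lifts of Hecke eigenforms on orthogonal modular varieties of any dimension $n\ge4$, and deduce that their zero divisors equidistribute. For $n\ge5$ we drop the Hecke condition and determine exactly which sequences of lifts have equidistributed mass.
\end{abstract}

\maketitle

\section{Introduction}

Fix a positive definite even lattice $L_0$ of rank $n-2$, let $U$ be the hyperbolic plane, and put
\[
K:=U\oplus L_0(-1),\qquad L:=U\oplus K,\qquad q(x):=\tfrac12(x,x).
\]
The lattice $L$ has signature $(2,n)$. The identity component $G$ of its real orthogonal group acts on the tube domain $\cD$ of points $Z=X+iY\in K\otimes\bC$ with $Y$ in the positive cone. Let $\Gamma_L\subset G$ be the group of isometries of $L$ acting trivially on $L'/L$, where $L'$ is the dual lattice. The quotient $\cX:=\Gamma_L\backslash\cD$ is an \emph{orthogonal modular variety} of dimension $n$, and we denote its invariant probability measure by $\mu$. Up to finite covers, the examples include the Hermitian modular varieties of degree two ($n=4$) and the period spaces of polarized K3 surfaces ($n=19$) and cubic fourfolds ($n=20$).

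Let $\kappa:=k+1-n/2$, and let
\[
g(\tau)=\sum_{\gamma\in L'/L}\ \sum_{0<D\in q(\gamma)+\bZ}c(D,\gamma)\,e(D\tau)\,\mathfrak e_\gamma
\]
be a cusp form of weight $\kappa$ for the Weil representation of $\Mp_2(\bZ)$ on $\bC[L'/L]$. Equivalently, $g$ is a Jacobi cusp form of weight $k$ and index $L_0$. Its \emph{Gritsenko lift}
\begin{equation}\label{eq:lift}
F(Z):=\sum_{\lambda}\sum_{d\mid\lambda}d^{k-1}c\big(q(\lambda/d),\lambda/d\big)\,e\big((\lambda,Z)\big),
\end{equation}
where $\lambda$ runs over the vectors of $K'$ in the positive cone, is a cusp form of weight $k$ for $\Gamma_L$; see \cite{oda,gritsenko,borcherds}. It defines a probability measure $\mu_F$ on $\cX$, proportional to $(Y,Y)^k|F(Z)|^2\dd\mu$.

The holomorphic version of the quantum unique ergodicity conjecture predicts that the mass of a Hecke eigenform equidistributes as its weight grows. Holowinsky and Soundararajan \cite{hs} proved this on the modular curve, and their method was carried over to Hilbert modular varieties in \cite{marshall,nelson_hilbert}. Cogdell and Luo \cite{cogdell_luo} stated the conjecture for Siegel modular forms. In higher rank there is no analogue of Watson's formula and the Fourier coefficients are not multiplicative, so attention has centered on lifts. Ikeda lifts were tested against particular Eisenstein series in \cite{liu,katsurada_kim}. The result closest to ours is due to J\"a\"asaari, Lester and Saha \cite{jls}. Under the Generalized Riemann Hypothesis they proved equidistribution of mass and zeros for Saito--Kurokawa lifts, which are the forms \eqref{eq:lift} with $L_0=A_1$ and $n=3$. For Laplace eigenfunctions, de Faveri and Shem-Tov \cite{dfst} treated lifts to a hyperbolic $4$-manifold. We know of no such theorem for the forms \eqref{eq:lift} with $n\ge4$, even a conditional one. Our main result covers all these dimensions.

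\begin{theorem}\label{thm:mass}
Let $n\ge4$. There is $l=l(n)$ such that, whenever $g$ is a Hecke eigenform and $\phi$ is a smooth function on $\cX$,
\[
\left|\int_\cX\phi\dd\mu_F-\int_\cX\phi\dd\mu\right|\lesssim k^{-1/16}\|\phi\|_l .
\]
\end{theorem}

Here $\|\phi\|_l$ is the $C^l$ norm, and $\phi$ need not have compact support. We have not tried to optimize the exponent. The argument says nothing about eigenforms that are not lifts, and it uses $n\ge4$.

Hecke operators enter the proof only to show that the first few Fourier coefficients of $g$ are small. Scale $g$ to have Petersson norm $1$ and set
\[
\ti c(D,\gamma):=c(D,\gamma)\left(\frac{\Gamma(\kappa-1)}{(4\pi D)^{\kappa-1}}\right)^{1/2},\qquad b(D):=\sum_\gamma|\ti c(D,\gamma)|^2 .
\]
Thus $b(D)$ is the mass of the $D$-th Fourier mode of $g$ in the strip $0\le\mathrm{Re}\,\tau\le1$. These numbers are the only obstruction to equidistribution.

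\begin{theorem}\label{thm:criterion}
Let $n\ge5$, and let $g$ run through any sequence of cusp forms of norm $1$ with $k\to\infty$. Then $\mu_F\to\mu$ weakly if and only if $b(D)\to0$ for every fixed $D$.
\end{theorem}

The condition fails for the Poincar\'e series of a fixed index, so some hypothesis on $g$ is needed in Theorem \ref{thm:mass}. Our last theorem concerns the zeros. Let $\Omega:=-\frac{i}{2\pi}\partial\bar\partial\log(Y,Y)$ be the invariant K\"ahler form on $\cD$.

\begin{theorem}\label{thm:zeros}
Let $n\ge4$. There is $\delta=\delta(n)>0$ such that, whenever $g$ is a Hecke eigenform and $\eta$ is a smooth compactly supported $(n-1,n-1)$-form on $\cD$,
\[
\frac1k\int_{\operatorname{div}F}\eta=\int_\cD\Omega\wedge\eta+\mathcal O_\eta(k^{-\delta}).
\]
\end{theorem}

All three theorems rest on one estimate, valid for every $g$ of norm $1$. To state it, put
\[
|\ti F(Z)|^2:=\frac{(2\pi)^k}{k!}(Y,Y)^k|F(Z)|^2,\quad \|\ti F\|^2:=\int_\cX|\ti F|^2\dd\mu,\quad \Delta(g):=\sum_{D\le k}\frac{b(D)}{D^{1/3}}.
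\]

\begin{lemma}\label{lem:key}
Let $n\ge4$. There is $l=l(n)$ such that every smooth $\phi$ with $\int\phi\dd\mu=0$ satisfies
\[
k\left|\int_\cX\phi\,|\ti F|^2\dd\mu\right|\lesssim\|\phi\|_l\left(\Delta(g)+k^{-1/9}+\|\ti F\|^2\right).
\]
\end{lemma}

Since $F$ is a theta lift, the integral in Lemma \ref{lem:key} is the pairing of $g\otimes\bar g$ with a theta function of genus two. This is the doubling identity behind the inner product formula of Rallis \cite{rallis}; seesaw identities were applied to the mass of automorphic forms by Nelson \cite{nelson_variance}. The difficulty is that the Schwartz function defining this theta function varies with $k$. By averaging over coherent states we replace it by a member of a bounded family, translated by one explicit element of $\Sp_4(\bR)$. We can then bound the theta function by a height in the cusp, as is customary for theta sums (see for instance \cite{marklof}), and the condition $\int\phi\dd\mu=0$ removes its largest term.

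In Section \ref{sec:main} we deduce the theorems from Lemma \ref{lem:key} and an estimate for $\|\ti F\|$. Section \ref{sec:theta} contains the proof of Lemma \ref{lem:key}, apart from two statements that are established in Sections \ref{sec:prop} and \ref{sec:height}. The norm $\|\ti F\|$ is estimated in Section \ref{sec:norm}.

\subsection*{Notation}
We put $e(x)=e^{2\pi ix}$ and $m=n+2$. The level of $L$ is $N$, so that all indices $D$ lie in $N^{-1}\bZ$. The relations $A\lesssim B$ and $A=\mathcal O(B)$ mean $|A|\le CB$, where $C$ may depend on $L$ and on any subscripts, but not on $k$ or $g$. If $A\lesssim B\lesssim A$ we write $A\asymp B$. The weight $k$ is always large. Functions on $\cX$ are identified with functions on $\Gamma_L\backslash G$, which carries the Haar probability measure $\mathrm dh$, and $\|\phi\|_l$ is the largest supremum norm of a left-invariant derivative of order at most $l$, in a fixed basis of the Lie algebra.

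\section{Proof of main results}\label{sec:main}

Besides Lemma \ref{lem:key} we need the size of the total mass.

\begin{lemma}\label{lem:norm}
If $n\ge5$ then $k\|\ti F\|^2\asymp1$. If $n=4$ then $k\|\ti F\|^2\gtrsim1/\log\log k$.
\end{lemma}

We also record two elementary bounds. For $T>0$ let
\[
B(T):=\int_{k/T}^\infty\int_0^1|g(x+iy)|^2y^\kappa\,\frac{\mathrm dx\dd y}{y^2}=\sum_Db(D)\,Q\!\left(\frac{4\pi Dk}{T}\right),
\]
where $Q(t):=\Gamma(\kappa-1)^{-1}\int_t^\infty u^{\kappa-2}e^{-u}\dd u$. We have $Q(t)\ge1/2$ for $t\le2k/3$, and $Q(t)\le2^ke^{-t/2}\le e^{-t/10}$ for $t\ge2k$. The region of integration covers the modular curve $\mathcal O(1+T/k)$ times. Therefore
\begin{equation}\label{eq:hecke_bound}
\sum_{D\le T}b(D)\le2B(20T)\lesssim1+\frac Tk .
\end{equation}
Using \eqref{eq:hecke_bound} and $D\ge1/N$ to sum the terms with $D>T$, we get for every $A>0$
\begin{equation}\label{eq:B_bound}
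B(T)\le\sum_{D\le T}b(D)+\mathcal O_A\big(e^{-k/2}\min\{1,T^A\}\big),\qquad 0<T\le k^3 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
We apply Lemma \ref{lem:key} to $\phi-\int\phi\dd\mu$ and divide by $k\|\ti F\|^2$. By Lemma \ref{lem:norm}, it is enough to show that $\Delta(g)\lesssim k^{-1/15}\log k$.

We use only the operators $T(p^2)$ with $p\equiv1\pmod N$ prime. Their action on Fourier coefficients (see \cite[Section 4]{bruinier_stein}) turns the eigenvalue equation into
\[
\lambda_p\,\ti c(D,\gamma)=\ti c(p^2D,\gamma)+\varepsilon_p(D)\,\ti c(D,\gamma)+\ti c(D/p^2,\gamma),\qquad|\varepsilon_p(D)|\le1 .
\]
Suppose that $p\nmid ND$ and $\ti c(D,\gamma)\ne0$, and let $t:=\ti c(p^2D,\gamma)/\ti c(D,\gamma)$. The equations at $D$ and $p^2D$ give
\[
\frac{\ti c(p^4D,\gamma)}{\ti c(D,\gamma)}=t\big(t+\varepsilon_p(D)-\varepsilon_p(p^2D)\big)-1 .
\]
If $|t|\le1/4$, this has modulus at least $7/16$. Hence $b(p^2D)+b(p^4D)\ge b(D)/16$ whenever $p\nmid ND$. For $D\le k^{1/5}$ we sum over the admissible primes $p\le(k/D)^{1/4}$ and use \eqref{eq:hecke_bound} with $T=k$. This gives $b(D)\lesssim(D/k)^{1/4}\log k$, and so
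\[
\Delta(g)\lesssim\frac{\log k}{k^{1/4}}\sum_{D\le k^{1/5}}D^{-1/12}+k^{-1/15}\sum_{D\le k}b(D)\lesssim k^{-1/15}\log k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By \eqref{eq:hecke_bound}, for every $T\ge1$,
\begin{equation}\label{eq:Delta_tail}
\Delta(g)\lesssim\sum_{D\le T}b(D)+T^{-1/3}.
\end{equation}
If each $b(D)$ tends to zero, then so does $\Delta(g)$, and Lemmas \ref{lem:key} and \ref{lem:norm} give $\mu_F\to\mu$.

For the converse, let $p_{D,\gamma}$ be the Poincar\'e series representing the functional $g\mapsto\ti c(D,\gamma)$, and let $\Pi_T$ be the orthogonal projection onto the span of those with $D\le T$. A point of $\cD$ corresponds to a positive plane in $L\otimes\bR$. Let $\cC_T\subset\cX$ be the image of the set of planes that contain some $\lambda\in L'$ with $0<q(\lambda)\le T$. This is a closed set of measure zero. At the end of Section \ref{sec:theta} we verify the following.

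\begin{claim}\label{claim:scar}
Fix $T$. Uniformly over $g$ of norm at most $1$ in the range of $\Pi_T$, we have $k|\ti F|^2\to0$ locally uniformly on $\cX\setminus\cC_T$.
\end{claim}

Assume that $\mu_F\to\mu$. Any subsequence has a further subsequence along which $\|\Pi_Tg\|$ converges for every integer $T$. The limits $\pi_T$ increase to some $\pi_\infty\le1$. By \eqref{eq:hecke_bound}, $b(D)\lesssim\|\Pi_Tg\|^2$ for $D\le T\le k$, so it suffices to prove that $\pi_\infty=0$.

Let $\epsilon>0$. Choose $T$ with $\pi_\infty^2-\pi_T^2<\epsilon^2$, and then $\phi\in C_c^\infty(\cX\setminus\cC_T)$ with $0\le\phi\le1$ and $\int\phi\dd\mu>1-\epsilon^2$. For a cusp form $f$ with lift $F_f$, define a seminorm by
\[
[f]^2:=k\int_\cX(1-\phi)|\ti F_f|^2\dd\mu .
\]
For $T'>T$ write $g=f_1+f_2+f_3$, where $f_1=\Pi_Tg$ and $f_2=(\Pi_{T'}-\Pi_T)g$. Our assumption and Lemma \ref{lem:norm} show that $[g]$ and $[f_2]$ are $\mathcal O(\epsilon)+o(1)$. The coefficients of $f_3$ vanish for $D\le T'$, so Lemma \ref{lem:key} and \eqref{eq:Delta_tail} give
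\[
[f_3]^2\lesssim\epsilon^2+\mathcal O_\phi(T'^{-1/3})+o(1).
\]
On the other hand, Claim \ref{claim:scar} and Lemma \ref{lem:norm} give $\pi_T\lesssim[f_1]+o(1)$. Letting $k\to\infty$ and then $T'\to\infty$, we find that $\pi_T\lesssim\epsilon$. Hence $\pi_\infty\lesssim\epsilon$, and $\epsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
We make the argument of Shiffman and Zelditch \cite{sz} and Rudnick \cite{rudnick} quantitative. Let $u:=k^{-1}\log(|\ti F|^2/\|\ti F\|^2)$. By the Poincar\'e--Lelong formula,
\[
\frac1k\int_{\operatorname{div}F}\eta-\int_\cD\Omega\wedge\eta=\frac i{2\pi}\int_\cD u\,\partial\bar\partial\eta ,
\]
so we have to bound the $L^1$ norm of $u$ on a fixed compact subset of $\cD$. Constants in this proof may depend on that set.

The factor $(Y,Y)^k$ varies by a bounded ratio on a ball of radius $1/k$. The sub-mean value inequality for $|F|^2$ on such a ball therefore gives $u\le Ck^{-1}\log k$.

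Put $r:=k^{-1/(17(2n+l))}$. A bump function on a ball of radius $r$, summed over $\Gamma_L$, has integral $\gtrsim r^{2n}$ and $C^l$ norm $\lesssim r^{-l}$. By Theorem \ref{thm:mass}, each such ball contains a point $Z_1$ where $|\ti F|^2\ge\frac12\|\ti F\|^2$, and thus $u(Z_1)\ge-1/k$. The function $u+C|Z-Z_1|^2$ is subharmonic for a suitable $C$. So the mean of $u$ over the ball of radius $2r$ about $Z_1$ is at least $-4Cr^2-1/k$. In view of the upper bound, the mean of $|u|$ over that ball is $\mathcal O(r^2)$. Covering the compact set by $\mathcal O(r^{-2n})$ balls of radius $r$, we get $\|u\|_{L^1}\lesssim r^2$.
\end{proof}

\section{The mass as a theta function of genus two}\label{sec:theta}

Choose coordinates on $V:=L\otimes\bR$ in which $2q(x)=x_1^2+x_2^2-x_3^2-\dots-x_m^2$, and let $|x|$ be the Euclidean norm. For $r=1,2$, let $\omega_r$ be the Weil representation of $\Mp_{2r}(\bR)$ on the Schwartz space $\cS(V^r)$. Up to scalars of modulus one, the element $\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$ multiplies by $e\big(\frac12\sum_{i,j}S_{ij}(\bx_i,\bx_j)\big)$, the element $\diag(M,{}^tM^{-1})$ sends $\Phi$ to $|\det M|^{m/2}\Phi(\bx M)$, and the Weyl elements act by partial Fourier transforms. This action commutes with the action $(h\Phi)(\bx)=\Phi(h^{-1}\bx)$ of $G$. The theta function
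\[
\theta_r(\sigma,h;\Phi):=\sum_{\lambda\in(L')^r}(\omega_r(\sigma)\Phi)(h^{-1}\lambda)\,\mathfrak e_{\lambda+L^r}
\]
is left $\Gamma_L$-invariant in $h$. In $\sigma$ it transforms under $\Mp_{2r}(\bZ)$ by a unitary representation \cite{weil}.

Regard $g$ as a function of weight $\kappa$ on $\Mp_2(\bR)$, and normalize the measure on $\cY:=\Mp_2(\bZ)\backslash\Mp_2(\bR)$ so that $g$ still has norm $1$. For a smooth vector $f$ in the representation generated by $g$, set
\[
\vartheta(f,\Phi)(h):=\int_\cY\langle\theta_1(s,h;\Phi),f(s)\rangle\dd s .
\]
The unit vector
\[
\Phi_j(x):=2^{m/4}\left(\frac{(2\pi)^j}{j!}\right)^{1/2}(x_1+ix_2)^je^{-\pi|x|^2}
\]
has weight $j+1-n/2$ under $\omega_1$. By \cite[Theorem 14.3]{borcherds}, the theta lift of $g$ formed with $(x_1+ix_2)^ke^{-\pi|x|^2}$ is the holomorphic form \eqref{eq:lift}, and its modulus is $(Y,Y)^{k/2}|F(Z)|$ times a constant independent of $k$. That is,
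\begin{equation}\label{eq:borcherds}
|\vartheta(g,\Phi_k)|=C_L|\ti F|,\qquad C_L>0,
\end{equation}
once the sign of $x_2$ is chosen to match the complex structure of $\cD$.

For $s_1,s_2\in\Mp_2(\bR)$, let $j(s_1,s_2)\in\Mp_4(\bR)$ act on $\cS(V^2)$ as $\omega_1(s_1)\otimes\overline{\omega_1(s_2)}$. It lies above $s_1\oplus\iota s_2\iota$, where $\iota=\diag(1,-1)$, and
\begin{equation}\label{eq:doubling}
\theta_2\big(j(s_1,s_2),h;\Phi\otimes\overline\Phi\big)=\theta_1(s_1,h;\Phi)\otimes\overline{\theta_1(s_2,h;\Phi)} .
\end{equation}
We measure the position of $\sigma\in\Mp_4(\bR)$ in the cusp by
\[
\hgt(\sigma):=\max_{0\ne v\in\bZ^4}|v\sigma|^{-2}.
\]
Finally, fix $\chi\in C_c^\infty(\Mp_2(\bR))$ with $\chi\ge0$ and $\chi(1)>0$, and put
\[
\psi(s_1,s_2):=\int\chi(s)\,g(s_1s)\otimes\overline{g(s_2s)}\dd s .
\]

\begin{proposition}\label{prop:reduction}
We have $\|\psi\|_{L^2(\cY^2)}\lesssim k^{-1/2}$. There is $\sigma_k\in\Mp_4(\bR)$ with
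\begin{equation}\label{eq:height_formula}
\hgt\big(j(s_1,s_2)\sigma_k\big)^{-1}=\min_{\substack{v_1,v_2\in\bZ^2\\(v_1,v_2)\ne0}}\left(\frac{|v_1s_1+v_2s_2|^2}{4k}+k|v_1s_1-v_2s_2|^2\right),
\end{equation}
and for each $\phi$ as in Lemma \ref{lem:key} there is a family $\Psi_h\in\cS(V^2)$, $h\in\Gamma_L\backslash G$, such that:
\begin{enumerate}
\item each Schwartz seminorm of $\Psi_h$ is $\mathcal O(\|\phi\|_l)$ uniformly in $h$ and $k$, where $l$ and the constant depend on the seminorm;
\item $\int(\omega_2(\sigma)\Psi_h)(0)\dd h=0$ for all $\sigma$;
\item the function $\Theta(\sigma):=\int\theta_2(\sigma,h;\Psi_h)\dd h$ satisfies
\[
k\left|\int\phi\,|\ti F|^2\dd\mu\right|\lesssim k^{3-m/2}\iint_{\cY^2}\big|\Theta(j(s_1,s_2)\sigma_k)\big|\,|\psi(s_1,s_2)|\dd s_1\dd s_2+\|\phi\|_0\|\ti F\|^2 .
\]
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:height}
Let $n\ge4$. For a family with property {\rm(1)}, the integral $\int|\theta_2(\sigma,h;\Psi_h)|\dd h$ is finite and of moderate growth in $\sigma$. If {\rm(2)} holds as well, then for some $l=l(n)$
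\[
|\Theta(\sigma)|\lesssim\|\phi\|_l\,\hgt(\sigma)^{m/4}.
\]
\end{lemma}

These two statements are proved in Sections \ref{sec:prop} and \ref{sec:height}.

\begin{proof}[Proof of Lemma \ref{lem:key}]
Assume that $\|\phi\|_l=1$, and abbreviate $\hgt:=\hgt(j(s_1,s_2)\sigma_k)$. We have to bound
\begin{equation}\label{eq:to_bound}
k^{3-m/2}\iint_{\cY^2}\hgt^{m/4}|\psi| .
\end{equation}
By Cauchy--Schwarz, the region $\hgt\le k^{1/4}$ contributes
\[
\lesssim k^{3-m/2}\cdot k^{m/16}\cdot k^{-1/2}\le k^{-1/8},
\]
because $m\ge6$. The rest contributes $\lesssim k^{3-m/2}\sum_RR^{m/4}I_R$, where $R$ runs over the numbers $2^ik^{1/4}$ with $i\ge0$, and
\[
I_R:=\sup_f\iint_{\hgt\ge R}|f(s_1)||f(s_2)|\dd s_1\dd s_2 .
\]
The supremum is over the translates $f=g(\,\cdot\,s)$ with $s\in\operatorname{supp}\chi$.

Fix such an $f$. For $u=(0,1)s\in\bR^2\setminus\{0\}$ let
\[
f^\sharp(u):=\int_0^1\left|f\left(\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)s\right)\right|\dd x,\qquad E(u):=\sum_{d\ge1}d^{-2}f^\sharp(u/d).
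\]
Write each nonzero $v\in\bZ^2$ as $d$ times a primitive vector and unfold. For any function $\xi\ge0$ on $\bR^2$ this gives
\begin{equation}\label{eq:unfold}
\int_\cY|f(s)|\sum_{v\ne0}\xi(vs)\dd s=C\int_{\bR^2}E(u)\xi(u)\dd u .
\end{equation}
Since $|u|^{-2}=\mathrm{Im}(s\cdot i)$ and $\chi$ has compact support, $\int_{|u|\le r}(f^\sharp)^2\lesssim B(Ckr^2)$. By Minkowski's inequality and \eqref{eq:B_bound}, with $T:=Ckr^2\le k^3$,
\begin{equation}\label{eq:E_bound}
\begin{split}
\int_{|u|\le r}E^2&\lesssim\Big(\sum_{d\ge1}d^{-1}B(T/d^2)^{1/2}\Big)^2\\
&\lesssim_A\log^2(2+T)\Big(\sum_{D\le T}b(D)+e^{-k/2}\min\{1,T^A\}\Big).
\end{split}
\end{equation}

If $\hgt\ge R$, then \eqref{eq:height_formula} provides $(v_1,v_2)\ne0$ with
\[
|v_1s_1-v_2s_2|\le(kR)^{-1/2},\qquad|v_1s_1|,\ |v_2s_2|\le2(k/R)^{1/2}.
\]
We bound the indicator of $\{\hgt\ge R\}$ by the number of such pairs. If one of the two vectors vanishes, we use \eqref{eq:unfold}, Cauchy--Schwarz and \eqref{eq:E_bound} with $r=(kR)^{-1/2}$. Here $T=C/R<1/N$, so these pairs contribute $\mathcal O_A(e^{-k/4}R^{-A/2})$ to $I_R$, which is negligible. For the other pairs we apply \eqref{eq:unfold} in both variables. They contribute
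\[
\lesssim\iint_{\substack{|u_1-u_2|\le(kR)^{-1/2}\\|u_1|,|u_2|\le2(k/R)^{1/2}}}E(u_1)E(u_2)\dd u_1\dd u_2\lesssim\frac1{kR}\int_{|u|\le2(k/R)^{1/2}}E^2 .
\]
Now \eqref{eq:E_bound} applies with $T=4Ck^2/R\lesssim k^{7/4}$, and
\[
k^{3-m/2}\,R^{m/4}\,(kR)^{-1}\asymp T^{-(n-2)/4}.
\]
Since $(n-2)/4\ge1/2$, summing over the dyadic values of $T$ shows that \eqref{eq:to_bound} is
\[
\lesssim k^{-1/8}+\sum_{D\lesssim k^{7/4}}b(D)\frac{\log^2(2+D)}{D^{1/2}}\lesssim\Delta(g)+k^{-1/8}\log^2k .
\]
In the last step we used \eqref{eq:hecke_bound} for the terms with $D>k$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:scar}]
We have $p_{D,-\gamma}=(-1)^kp_{D,\gamma}$. Keep one $\gamma$ from each pair $\pm\gamma$, and discard those with $\gamma=-\gamma$ when $k$ is odd. By Petersson's formula \cite[Section 1.2]{bruinier} and the bound $|J_{\kappa-1}(x)|\le(x/2)^{\kappa-1}/\Gamma(\kappa)$, the Gram matrix of the remaining $p_{D,\gamma}$ with $D\le T$ is a fixed positive diagonal matrix plus $o(1)$. It is therefore enough to take $g=p_{D,\gamma}$.

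In that case the integral in \eqref{eq:borcherds} unfolds. Write $x=h^{-1}\lambda$ and $\varrho^2=x_1^2+x_2^2$, so that $|x|^2+2D=2\varrho^2$ when $q(\lambda)=D$. Then
\[
|\ti F(h)|\lesssim\left(\frac{(4\pi D)^{\kappa-1}(2\pi)^k}{\Gamma(\kappa-1)\,k!}\right)^{1/2}\sum_{q(\lambda)=D}\varrho^k\int_0^\infty y^{k-1}e^{-2\pi\varrho^2y}\dd y\lesssim k^{\mathcal O(1)}\sum_{q(\lambda)=D}\left(\frac{2D}{\varrho^2}\right)^{k/2}.
\]
On a compact set disjoint from $\cC_T$, the difference $\varrho^2-2D=x_3^2+\dots+x_m^2$ is bounded away from zero, and $\varrho\gtrsim|\lambda|$. So the last sum is exponentially small in $k$.
\end{proof}

\section{Proof of Proposition \ref{prop:reduction}}\label{sec:prop}

We use the Wigner transform
\[
(\cW\Xi)(x,\xi):=\int_V\Xi\left(x+\tfrac y2,x-\tfrac y2\right)e\big(-(y,\xi)\big)\dd y,\qquad\Xi\in\cS(V^2),
\]
and the coherent states
\[
C_z:=e^{-|z|^2/2}\sum_{j\ge0}\frac{z^j}{\sqrt{j!}}\,\Phi_j=2^{m/4}\exp\left(-\tfrac12|z|^2+\sqrt{2\pi}\,z(x_1+ix_2)-\pi|x|^2\right),\quad z\in\bC .
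\]
Two standard facts are needed (see \cite[Chapters 1 and 4]{folland}). First, $\cW$ intertwines the diagonal action of $G\times\Mp_2(\bR)$ on the kernels $\Phi\otimes\overline\Phi$ with a volume-preserving linear action $\bx\mapsto(h,s)\cdot\bx$ on $V^2=V\otimes\bR^2$, in which $s$ acts on $\bR^2$ through $\SL_2(\bR)$. Second,
\begin{equation}\label{eq:wigner_coherent}
\cW(C_z\otimes\overline{C_z})(\bx)=2^me^{-2\pi|\bx-\bx_z|^2},
\end{equation}
where $\bx_z$ is real-linear in $z$ and consists of two orthogonal vectors of length $|z|/\sqrt{2\pi}$ in the $(x_1,x_2)$-plane.

The form $g$ generates a holomorphic discrete series representation. Let $g_0=g,g_1,g_2,\dots$ be an orthonormal basis of it with $g_i$ of weight $\kappa+2i$, and put
\[
F_i:=\vartheta(g_i,\Phi_{k+2i}).
\]
By \eqref{eq:borcherds}, $|F_0|=C_L|\ti F|$. The other $F_i$ will appear as error terms.

\begin{claim}\label{claim:excited}
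In $L^2(\Gamma_L\backslash G)$ we have $\sum_{i\ge1}\|F_i\|^2\lesssim k^{-1}\|F_0\|^2$.
\end{claim}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
We begin with $\sigma_k$. The transform $\cW$ is the change of variables by $M=\left(\begin{smallmatrix}1&1\\1/2&-1/2\end{smallmatrix}\right)$, followed by a Fourier transform in the second variable. Up to a scalar of modulus one it therefore equals $\omega_2(c^{-1})$, where $c\in\Mp_4(\bR)$ acts on row vectors by
\[
(p_1,p_2,d_1,d_2)\,c=\left(\tfrac12(p_1+p_2),\ \pm\tfrac12(d_1-d_2),\ d_1+d_2,\ \mp(p_1-p_2)\right).
\]
Let $\sigma_k:=c\cdot\diag(k^{-1/2},k^{-1/2},k^{1/2},k^{1/2})$. In the coordinates $v_1=(p_1,d_1)$ and $v_2=(p_2,-d_2)$, the element $j(s_1,s_2)$ acts by $(v_1,v_2)\mapsto(v_1s_1,v_2s_2)$. This proves \eqref{eq:height_formula}.

Next we construct $\Psi_h$. Fix $\beta\in C_c^\infty(G)$ with $\int\beta=1$, and a smooth $w:\bR\to[0,1]$ that is supported in $[\frac12,2]$ and equals $1$ near $1$. For $h\in\Gamma_L\backslash G$ define
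\[
\Xi_h:=\iiint\phi(hh')\beta(h')\chi(s)\,w\!\left(\frac{|z|^2}k\right)\big(h'\omega_1(s)C_z\big)\otimes\overline{\big(h'\omega_1(s)C_z\big)}\dd^2z\dd s\dd h',
\]
and $\Psi_h(\bx):=k^{m-1}(\cW\Xi_h)(\sqrt k\,\bx)$. Up to a scalar of modulus one,
\begin{equation}\label{eq:Xi_Psi}
\Xi_h=k^{1-m/2}\,\omega_2(\sigma_k)\Psi_h .
\end{equation}

To prove (1), substitute $z=\sqrt k\,\zeta$ and use \eqref{eq:wigner_coherent}. We get
\[
\Psi_h(\bx)=\iiint\phi(hh')\beta(h')\chi(s)w(|\zeta|^2)\;\mathcal G_k\big((h',s)^{-1}\cdot\bx-\bx_\zeta\big)\dd^2\zeta\dd s\dd h',
\]
where $\mathcal G_k(\mathbf y):=(2k)^me^{-2\pi k|\mathbf y|^2}$ is a probability density on $V^2$. The map
\begin{equation}\label{eq:submersion}
(h',s,\zeta)\longmapsto(h',s)\cdot(\bx_\zeta+\mathbf y)
\end{equation}
is a submersion when $\mathbf y=0$ and $\zeta\ne0$. Indeed, the Gram matrix of $\bx_\zeta$ is positive definite, the group $\SL_2(\bR)$ together with the dilations of $\zeta$ acts transitively on such Gram matrices, and by Witt's theorem $G$ is locally transitive on the pairs with a given one. By compactness, \eqref{eq:submersion} is a submersion on the support of the integrand for all $\mathbf y$ in a fixed closed ball about $0$.

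Split $\mathcal G_k$ by a smooth cutoff supported in this ball and equal to $1$ near $0$. The outer part has exponentially small Schwartz seminorms, and so does its contribution to $\Psi_h$. The contribution of the inner part is an average over $\mathbf y$ of the push-forwards under \eqref{eq:submersion} of the density $\phi(hh')\beta(h')\chi(s)w(|\zeta|^2)$. These are smooth functions supported in a fixed compact set, and their derivatives of order $l$ are $\mathcal O_l(\|\phi\|_l)$. This proves (1).

For (2), note that $\Psi_h=\int\phi(hh')\beta(h')\,h'\Psi\dd h'$ for a Schwartz function $\Psi$ independent of $h$. The group $G$ commutes with $\omega_2$ and fixes the origin. Hence
\[
\int(\omega_2(\sigma)\Psi_h)(0)\dd h=(\omega_2(\sigma)\Psi)(0)\int\phi\dd\mu=0 .
\]

It remains to prove (3) and the bound for $\psi$. Write $sg:=g(\,\cdot\,s)$ and $t_i(s):=\langle sg,g_i\rangle$. We have $\vartheta(s'g,\omega_1(s)C_z)=\vartheta(s^{-1}s'g,C_z)$. Comparing weights, $\vartheta(g_i,\Phi_j)$ vanishes unless $j=k+2i$. Integrating first over the argument of $z$, we obtain
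\[
\int w\!\left(\frac{|z|^2}k\right)\big|\vartheta(s'g,\omega_1(s)C_z)\big|^2\dd^2z=\sum_{i\ge0}w_i\,|t_i(s^{-1}s')|^2\,|F_i|^2,
\]
where
\[
w_i:=\pi\int_0^\infty w(r/k)\,\frac{r^{k+2i}e^{-r}}{(k+2i)!}\dd r .
\]
Thus $0\le w_i\le\pi$, and $w_0\to\pi$ as $k\to\infty$. Combining this with \eqref{eq:doubling} and \eqref{eq:Xi_Psi} gives
\begin{equation}\label{eq:identity}
\Big|\sum_{i\ge0}\alpha_iw_i\int\phi\,|F_i|^2\dd h\Big|=k^{1-m/2}\,\Big|\iint_{\cY^2}\big\langle\Theta(j(s_1,s_2)\sigma_k),\psi(s_1,s_2)\big\rangle\dd s_1\dd s_2\Big|,
\end{equation}
with
\[
\alpha_i:=\iint\chi(s)\chi(s')\,|t_i(s^{-1}s')|^2\dd s\dd s' .
\]
The order of integration may be changed by the first part of Lemma \ref{lem:height} and the rapid decay of $g$.

The formal degree of the discrete series is $\asymp k$, so Schur orthogonality gives $\alpha_i\lesssim1/k$ for all $i$. Moreover $|t_0(s)|=\cosh(r/2)^{-\kappa}$, where $r$ is the hyperbolic distance from $i$ to $s\cdot i$. Hence $\alpha_0\asymp1/k$. As $\|\psi\|^2=\alpha_0$, this proves the bound for $\psi$. Finally, we multiply \eqref{eq:identity} by $k^2$ and estimate the terms with $i\ge1$ by Claim \ref{claim:excited}. The result is (3).
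\end{proof}

\begin{proof}[Proof of Claim \ref{claim:excited}]
Let $\mathsf a_j:=\sqrt\pi\,x_j-(2\sqrt\pi)^{-1}\partial_j$ be the creation operators, and put
\[
A:=\frac{\mathsf a_1+i\mathsf a_2}{\sqrt2},\qquad A':=\frac{\mathsf a_1-i\mathsf a_2}{\sqrt2},\qquad B_a:=\mathsf a_{a+2}\quad(1\le a\le n).
\]
Then $A\Phi_j=\sqrt{j+1}\,\Phi_{j+1}$ and $A'^*\Phi_j=0$. The lowering operator of $\Mp_2(\bR)$ acts as $\Lambda:=A^*A'^*-\frac12\sum_aB_a^2$. With this normalization, $\|(\Lambda^*)^ig\|^2=i!\,(\kappa)_i$, where $(x)_i$ is the rising factorial. The complexified Lie algebra of $G$ contains elements acting as
\[
P_a:=AB_a-A'^*B_a^*,\qquad P_a^*,\qquad H:=AA^*-A'A'^*,\qquad J_{ba}:=B_bB_a^*-B_aB_b^* .
\]
They satisfy
\begin{equation}\label{eq:commutators}
[P_a^*,P_b]=\delta_{ab}H+J_{ba},\qquad[H,P_b]=P_b,\qquad[J_{ba},P_c]=\delta_{ac}P_b-\delta_{bc}P_a .
\end{equation}

Let $P:=\sum_aP_a^2$. The operator $A'^*$ commutes with $A$ and the $B_a$ and kills every $\Phi_j$. It follows that
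\[
\Lambda^i\Phi_{k+2i}=(-2)^{-i}\,(k+1)_{2i}^{-1/2}\,P^i\Phi_k .
\]
By the equivariance of $\vartheta$, the functions $u_i:=P^iF_0$ therefore satisfy
\begin{equation}\label{eq:Fi_ui}
\|F_i\|^2=\frac{\|u_i\|^2}{4^i\,(k+1)_{2i}\,i!\,(\kappa)_i}.
\end{equation}

Since $F_0$ is a holomorphic cusp form of weight $k$, all its derivatives lie in $L^2$, and $P_a^*F_0=0$, $HF_0=kF_0$, $J_{ba}F_0=0$. If $u$ is killed by all $J_{ba}$ and $Hu=\ell u$, then \eqref{eq:commutators} gives $[P_a^*,P]u=(2\ell+2-n)P_au$. By induction,
\[
P_a^*u_i=2i(\kappa+i-1)P_au_{i-1},\qquad\sum_aP_a^*P_au_{i-1}=(k+i-1)(n+2i-2)\,u_{i-1}.
\]
Hence $\|u_i\|^2=2i(\kappa+i-1)(k+i-1)(n+2i-2)\|u_{i-1}\|^2$, and \eqref{eq:Fi_ui} becomes
\[
\|F_i\|^2=\frac{(k+i-1)(n/2+i-1)}{(k+2i)(k+2i-1)}\,\|F_{i-1}\|^2 .
\]
The factor on the right is $\mathcal O(1/k)$ for $i=1$. For $k\ge n$ it is at most $1/2$ for every $i$, and the claim follows.
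\end{proof}

\section{Proof of Lemma \ref{lem:height}}\label{sec:height}

Fix $A>m$, and for $h\in\Gamma_L\backslash G$ let
\[
\cN(h,t):=\sum_{0\ne\lambda\in L'}\big(1+t|h^{-1}\lambda|\big)^{-A}.
\]
The lemma reduces to the following mean value estimate.

\begin{claim}\label{claim:lattice}
If $n\ge4$ and $t\gtrsim1$, then $\int\big(\cN(h,t)+\cN(h,t)^2\big)\dd h\lesssim t^{-n}$.
\end{claim}

\begin{proof}
The quotient $\Gamma_L\backslash G$ is covered by finitely many rational translates of a Siegel set \cite{borel}. On each of them there are coordinates $0<a_1\lesssim a_2\lesssim1$ with the following properties. After a linear map of bounded distortion, $h^{-1}L'$ is contained in a rectangular lattice with sides comparable to
\[
a_1,\ a_2,\ 1,\dots,1,\ a_2^{-1},\ a_1^{-1}.
\]
The Haar measure projects to a multiple of $a_1^na_2^{n-2}\,\frac{\mathrm da_1}{a_1}\frac{\mathrm da_2}{a_2}$.

If $ta_1\ge1$, then $\cN\lesssim(ta_1)^{-A}$, and this region contributes $\mathcal O(t^{-n})$. If $ta_1<1$, then $\cN\lesssim(ta_1)^{-1}\big(1+(ta_2)^{-1}\big)$. The last factor is bounded both by $C(ta_1)^{-1}$ and by $Ca_2^{-1}$, so $\cN+\cN^2\lesssim(ta_1)^{-3}a_2^{-1}$. Since $n\ge4$, this region contributes
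\[
\lesssim t^{-3}\int_0^{1/t}a_1^{n-3}\,\frac{\mathrm da_1}{a_1}\int_0^Ca_2^{n-3}\,\frac{\mathrm da_2}{a_2}\lesssim t^{-n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:height}]
The functions $|\theta_2|$, $|\Theta|$ and $\hgt$ are left invariant under $\Mp_4(\bZ)$. We may therefore assume that $\sigma$ lies in a Siegel set:
\[
\sigma=\begin{pmatrix}1&S\\0&1\end{pmatrix}\begin{pmatrix}M&0\\0&{}^tM^{-1}\end{pmatrix}\sigma_0,\qquad M=\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}\sqrt{y_1}&0\\0&\sqrt{y_2}\end{pmatrix},
\]
where $|u|\le1$, $y_1\gtrsim y_2\gtrsim1$, and $\sigma_0$ is in the maximal compact subgroup. The vector $v=(0,0,1,0)$ shows that $\hgt(\sigma)\ge y_1$.

By (1) and compactness, there is $l=l(n)$ with $|(\omega_2(\sigma_0)\Psi_h)(\bx)|\lesssim\|\phi\|_l(1+|\bx|)^{-2A}$. Also $|\bx M|\gtrsim\sqrt{y_2}\,|\bx|$. So the terms of $\theta_2(\sigma,h;\Psi_h)$ with $\lambda\ne(0,0)$ have total size
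\[
\lesssim\|\phi\|_l\,(y_1y_2)^{m/4}\Big(\big(1+\cN(h,\sqrt{y_2})\big)^2-1\Big),
\]
while the term $\lambda=(0,0)$ is $\mathcal O\big(\|\phi\|_l(y_1y_2)^{m/4}\big)$. Claim \ref{claim:lattice} now gives the first assertion. Under (2), the term $\lambda=(0,0)$ integrates to zero. Since $n/2\ge m/4$, we conclude that
\[
|\Theta(\sigma)|\lesssim\|\phi\|_l\,(y_1y_2)^{m/4}y_2^{-n/2}\lesssim\|\phi\|_l\,y_1^{m/4}.\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lem:norm}}\label{sec:norm}

We apply Parseval's identity to \eqref{eq:lift}. For $Y$ in the positive cone write $\langle Y\rangle:=(Y,Y)^{1/2}$. The cone is the product of $\bR_{>0}$ and a hyperbolic space of dimension $n-1$, and we give it the corresponding invariant metric and measure $\mathrm d^*Y$. For $\lambda$ in the cone, polar coordinates give
\begin{equation}\label{eq:cone_integral}
\int\langle Y\rangle^{2k}e^{-4\pi(\lambda,Y)}\dd^*Y=\frac{C\,\Gamma(2k)}{(4\pi\langle\lambda\rangle)^{2k}}\int_0^\infty\frac{\sinh^{n-2}r}{\cosh^{2k}r}\dd r\asymp\frac{\Gamma(2k)\,k^{-(n-1)/2}}{(32\pi^2q(\lambda))^k}.
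\end{equation}
Let $\nu_\lambda$ be the probability measure proportional to the integrand, and let $Y_\lambda:=k\lambda/(4\pi q(\lambda))$. The density of $\nu_\lambda$ is proportional to $\exp(-2k(e^t\cosh r-t))$, where $e^t=\langle Y\rangle/\langle Y_\lambda\rangle$ and $r$ is the hyperbolic distance between the rays through $Y$ and $\lambda$. Hence, for large $k$, the measure $\nu_\lambda$ gives mass at least $1/2$ to the unit ball about $Y_\lambda$, and mass $\mathcal O_A(e^{-A\varrho})$ to the complement of the ball of radius $\varrho$.

For a compact subset $\cB$ of the cone, let
\[
I(\cB):=\int_\cB\int_{(K\otimes\bR)/K}|\ti F(X+iY)|^2\dd X\dd^*Y .
\]
The duplication formula gives $\Gamma(2k)k^{-(n-1)/2}/k!\asymp4^k\,\Gamma(\kappa-1)$. Together with \eqref{eq:lift} and \eqref{eq:cone_integral}, this yields
\begin{equation}\label{eq:parseval}
I(\cB)\asymp\sum_\lambda|\alpha(\lambda)|^2\,\nu_\lambda(\cB),\qquad\alpha(\lambda):=\sum_{d\mid\lambda}\frac{\ti c\big(q(\lambda/d),\lambda/d\big)}{d\;q(\lambda/d)^{n/4}}.
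\end{equation}
The relevant vectors have $q(\lambda)\asymp k^2$, and we first check that $g$ has enough mass in that range.

\begin{claim}\label{claim:long_range}
There are constants $0<c_1<c_2$ such that $\sum_{c_1k^2\le D\le c_2k^2}b(D)\gtrsim k$.
\end{claim}

\begin{proof}
By \eqref{eq:B_bound}, all but $o(1)$ of the mass of $g$ in the standard fundamental domain lies below height $2Nk$. Let $\tau$ be a point below this height, and let $T=c_2k^2$ with $c_2$ large. Counting primitive lattice points in a disc, we see that the orbit of $\tau$ has $\gtrsim T/k$ points in the strip above height $k/T$. Thus $B(T)\gtrsim T/k$, and \eqref{eq:B_bound} gives $\sum_{D\le T}b(D)\gtrsim k$. By \eqref{eq:hecke_bound}, the terms with $D<c_1k^2$ make up at most half of this sum if $c_1$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
We start with the lower bound. Write the vectors of $K'$ as $\lambda=(a,a',\nu)$ with $a,a'\in\bZ$ and $\nu\in L_0'$, so that $q(\lambda)=aa'-q_0(\nu)$ with $q_0$ positive definite. Fix $\gamma$ and $D\in q(\gamma)+\bZ$ with $c_1k^2\le D\le c_2k^2$. For $a\in[\sqrt D,2\sqrt D]$ coprime to $2N$, consider the classes $\nu\in(\gamma+L_0)/aL_0$ such that
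\[
q_0(\nu)+D\equiv0\pmod a,\qquad\nu\notin pL_0'\quad\text{for all primes }p\mid a .
\]
Each class, represented by a vector of length $\mathcal O(a)$, determines a primitive $\lambda\in\gamma+K$ in the positive cone with $q(\lambda)=D$ and $|\lambda|\lesssim k$.

Suppose that $n\ge5$. For odd $p$, a nondegenerate form in $n-2$ variables over $\mathbb F_p$ takes each value on at least $p^{n-3}(1-1/p)$ nonzero vectors. By Hensel's lemma, there are at least $a^{n-3}\prod_{p\mid a}(1-1/p)$ classes as above. Summing over $a$, we find $\gtrsim D^{n/2-1}$ vectors $\lambda$. If $n=4$, the count over $\mathbb F_p$ is still valid for nonzero values. We then keep only those $a$ that are coprime to $ND$, which costs a factor $\prod_{p\mid ND}(1-1/p)\gtrsim1/\log\log k$.

For all these $\lambda$, the unit ball about $Y_\lambda$ lies in one fixed compact set $\cB$. When $n\ge5$, \eqref{eq:parseval} and Claim \ref{claim:long_range} give
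\[
\|\ti F\|^2\gtrsim I(\cB)\gtrsim\sum_{c_1k^2\le D\le c_2k^2}\frac{b(D)}D\gtrsim\frac1k .
\]
When $n=4$ the same holds with the extra factor $1/\log\log k$.

We turn to the upper bound, so let $n\ge5$. We use the classical consequence of the circle method that a nondegenerate rational quadratic form in $n\ge5$ variables takes any given value at $\mathcal O(T^{n-2})$ lattice points of length at most $T$, uniformly in that value and in $T\gtrsim1$. Let $e_\lambda$ be the largest integer dividing $\lambda$ in $K'$. Since $\sum_ee^{3/2-(n-2)}$ converges,
\begin{equation}\label{eq:quadric}
\sum_{q(\lambda)=D,\ |\lambda|\le T}e_\lambda^{3/2}\lesssim T^{n-2}.
\end{equation}
As $d$ runs over the divisors of $\lambda$, the integers $e_{\lambda/d}$ are distinct. By Cauchy--Schwarz,
\[
|\alpha(\lambda)|^2\lesssim\sum_{d\mid\lambda}e_{\lambda/d}^{3/2}\;\frac{b(q(\lambda/d))}{d^2\,q(\lambda/d)^{n/2}} .
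\]
For $j\ge0$, let $S_j$ be the set of $\lambda$ with $|\lambda|\le2^jk$ and $q(\lambda)\ge2^{-j}k^2$. Applying \eqref{eq:quadric} and \eqref{eq:hecke_bound} to the vectors $\lambda/d$, we get
\[
\sum_{\lambda\in S_j}|\alpha(\lambda)|^2\lesssim2^{\mathcal O(j)}\sum_{d\lesssim2^jk}\frac1{d^2}\left(\frac kd\right)^{-n}\left(\frac kd\right)^{n-2}\left(1+\frac k{d^2}\right)\lesssim\frac{2^{\mathcal O(j)}}k .
\]
For a fixed $\cB$ and $\lambda\notin S_j$, the tail bound for $\nu_\lambda$ gives $\nu_\lambda(\cB)\lesssim_A2^{-Aj}$. Hence $I(\cB)\lesssim1/k$ by \eqref{eq:parseval}. In particular, $\int\phi_0|\ti F|^2\dd\mu\lesssim1/k$ for a fixed $\phi_0\in C_c^\infty(\cX)$ of integral $1$. We apply Lemma \ref{lem:key}, whose proof did not use the present lemma, to $1-\phi_0$. Since $\Delta(g)\lesssim1$, it gives
\[
\|\ti F\|^2\lesssim\frac1k+\frac{\|\ti F\|^2}k ,
\]
and so $\|\ti F\|^2\lesssim1/k$ for large $k$.
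\end{proof}

\end{document}
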